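\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Topological fibrations of Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a simply connected compact manifold with holonomy $SU(n)$ or $Sp(n)$ is not a fiber bundle, smooth or topological, over any manifold of intermediate dimension. More generally, every fibration of a compact K\"ahler manifold with $c_1=0$ whose base and fiber are finite complexes becomes, after a finite covering and up to rational homotopy, the projection onto a real torus and some of the Beauville-Bogomolov factors. As an application, a holomorphic homotopy fiber bundle with Calabi-Yau total space is a holomorphic fiber bundle.
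\end{abstract}
\maketitle

\section{Introduction}
By a Calabi-Yau manifold we mean a compact connected K\"ahler manifold $X$ whose real first Chern class vanishes. The decomposition theorem \cite{Be, Bo}, which rests on Yau's theorem \cite{Y}, provides a finite unramified covering of $X$ of the form
$$T\times X_1\times\dots\times X_r,$$
where $T$ is a complex torus and each $X_i$ is \emph{irreducible}. This means that $X_i$ is simply connected and has holonomy $SU(n)$, $n\geq 3$, or $Sp(n)$, $n\geq 1$. Its algebra of holomorphic forms is then generated by a volume form or by a symplectic form, respectively. For $I\subset\{1,\dots,r\}$ we write $X_I=\prod_{i\in I}X_i$.

Tosatti and Zhang \cite{TZ} asked which fibrations of a Calabi-Yau manifold have no singular fibers. They showed that a holomorphic submersion from a compact K\"ahler manifold with trivial canonical bundle onto a K\"ahler manifold is a holomorphic fiber bundle over a Calabi-Yau base. However, many of the fibrations which occur in mirror symmetry and in the collapsing of Ricci-flat metrics are not holomorphic \cite{SYZ}. Their fibers need not have complex structures, so there is no period map to study.

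In this paper we answer the same question for arbitrary continuous maps. It turns out that singular fibers are forced by the homotopy type of $X$ alone.

\begin{theorem}\label{main}
Let $X$ be an irreducible Calabi-Yau manifold, and $B$ a closed connected manifold with $0<\dim_\R B<\dim_\R X$. Then there is no smooth submersion, and no topological fiber bundle, $X\to B$. In fact there is no continuous map $\pi:X\to B$ for which all the sheaves $R^i\pi_*\Q$ are locally constant of finite rank.
\end{theorem}

In general $X$ does fiber, and we determine all of its fibrations up to finite coverings and rational homotopy. We call a map of connected spaces a \emph{rational equivalence} if it induces isomorphisms on $\pi_1$ and on $\pi_i\otimes\Q$ for $i\geq 2$. Such a map is an isomorphism on rational cohomology.

\begin{theorem}\label{main1}
Let $X$ be a Calabi-Yau manifold and $\pi:X\to B$ a continuous map to a connected finite complex, whose homotopy fiber has the homotopy type of a finite complex. Then $\pi$ lifts to a map of finite coverings
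$$\pi':X'=T\times X_1\times\dots\times X_r\to B',$$
and there are a splitting $T=T_0\times T_1$ into real subtori and a partition $\{1,\dots,r\}=I\sqcup J$, such that:
\begin{itemize}
\item[(a)] $(\pi',\mathrm{pr}):X'\to B'\times (T_0\times X_J)$ is a rational equivalence;
\item[(b)] $\pi'$ is trivial on $\pi_1(T_0)$, and restricts to a rational equivalence $T_1\times X_I\to B'$;
\item[(c)] $\pi'^*$ maps $H^*(B',\Q)$ isomorphically onto the subring $H^*(T_1\times X_I,\Q)$ of $H^*(X',\Q)$.
\end{itemize}
\end{theorem}

By Ehresmann's theorem this applies to every smooth submersion from $X$ onto a connected manifold. The conclusion is rational. We do not claim that such a submersion becomes smoothly trivial.

For holomorphic maps the conclusion can be made exact. Following \cite{FK}, a proper holomorphic map $f:X\to Y$ is a \emph{homotopy fiber bundle} if $Y$ is covered by open sets $U$ such that $f^{-1}(y)\hookrightarrow f^{-1}(U)$ is a homotopy equivalence for all $y\in U$. Fern\'andez de Bobadilla and Koll\'ar conjectured that such a map is a submersion whenever $X$ is smooth. Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW} have recently disproved their smoothness conjecture, but there are no counterexamples of this kind with Calabi-Yau total space:

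\begin{theorem}\label{main2}
Let $f:X\to Y$ be a surjective holomorphic map with connected fibers from a Calabi-Yau manifold to a normal complex space. If $f$ is a homotopy fiber bundle, then $Y$ is a Calabi-Yau manifold and $f$ is a holomorphic fiber bundle.
\end{theorem}

This contains the theorem of \cite{TZ} quoted above, and the proof uses neither period maps nor a Schwarz Lemma. There are also Riemannian consequences, which hold for all metrics on $X$.

\begin{corollary}\label{cor}
An irreducible Calabi-Yau manifold $X$ has no Riemannian foliation of positive dimension and codimension. Moreover, no sequence of metrics on $X$ with a uniform lower bound on the sectional curvature converges, in the Gromov-Hausdorff sense, to a closed Riemannian manifold $B$ with $0<\dim_\R B<\dim_\R X$.
\end{corollary}

Earlier isotriviality theorems for holomorphic families of Calabi-Yau manifolds are due to Fang-Lu \cite{FL} and Zhang-Zuo \cite{ZZ}. The closest results that we know for non-holomorphic maps concern the exceptional holonomy groups. Baraglia \cite{Ba} showed that a compact manifold with holonomy $G_2$ does not fiber over a $3$-manifold, and Lin-Majewski-Rzemieniecki \cite{LMR} ruled out smooth Cayley fibrations of compact manifolds with holonomy $\mathrm{Spin}(7)$. Both proofs rely on the topology of smooth $4$-manifolds, and so are tied to a particular fiber dimension. The problem of finding manifolds with no nontrivial fibrations by finite complexes was studied by Casson-Gottlieb \cite{CG}, who used the transfer.

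Our proof starts from an observation about Hodge types. If $X$ has holonomy $SU(n)$, then the classes of the volume form and of its conjugate annihilate all other Hodge types of positive degree. So the complex cohomology ring of $X$ looks like that of a connected sum with $S^n\times S^n$. If $X$ has holonomy $Sp(n)$, a summand $S^{2n+1}\times S^{2n+1}$ appears after we kill the symplectic form and its conjugate by a Koszul complex. On the other hand, finiteness of the fiber says that the cochains of $X$ vanish in the singularity category of the cochains of $B$. We play these two facts against each other by counting indecomposable summands in that category. For irreducible $X$ the outcome is that either $B$ is rationally trivial, or a class in $H^2(X,\R)$ with nonzero top power comes from $B$.

Several of the algebraic tools are adapted from commutative algebra and representation theory. Singularity categories are due to Buchweitz \cite{Bu} and Orlov \cite{Or}, connected sums of Gorenstein rings are studied in \cite{AAM}, and the first half of Lemma \ref{faithful} is a form of Auslander-Reiten duality \cite{ARS}.

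In section \ref{sect1} we reduce Theorems \ref{main} and \ref{main1} and Corollary \ref{cor} to one statement about simply connected spaces, and we construct the algebraic models that we need. That statement is proved in section \ref{sect2}, and Theorem \ref{main2} in section \ref{sect3}.

\section{Preliminary results}\label{sect1}
We say that a space is \emph{rationally finite} if its total rational homology is finite dimensional. Choosing base points, we regard $X_I$ as a submanifold of $X_1\times\dots\times X_r$. Everything will be deduced from the following theorem.

\begin{theorem}\label{core}
Let $X_1,\dots,X_r$ be irreducible Calabi-Yau manifolds, $B$ a simply connected and rationally finite CW complex, and $\pi:X_1\times\dots\times X_r\to B$ a map with rationally finite homotopy fiber. Then $\pi|_{X_I}:X_I\to B$ is a rational equivalence for some, possibly empty, $I\subset\{1,\dots,r\}$.
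\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{core}]
The last assertion implies the others. Suppose that the sheaves $R^i\pi_*\Q$ are locally constant of finite rank. They vanish for $i>\dim_\R X$. Let $P$ be the space of paths in $B$ starting at a point $b$, so that $F=X\times_BP$ is the homotopy fiber. By proper base change, the higher direct images of $\Q$ under $F\to P$ are pulled back from $B$. As $P$ is contractible they are constant, and the Leray spectral sequence gives $H^i(F,\Q)\cong (R^i\pi_*\Q)_b$. Here sheaf cohomology agrees with singular cohomology, since both are homotopy invariant and $F$ has the homotopy type of a CW complex.

Thus $F$ is rationally finite. In particular $\pi_1(B)=\pi_0(F)$ is finite, so the universal cover $\ti B$ is a closed orientable manifold. The homotopy fiber of a lift $X\to\ti B$ is a component of $F$. By Theorem \ref{core}, $\ti B$ has the rational cohomology of a point or of $X$, and both are excluded by the value of $\dim_\R B$.
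\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} assuming Theorem \ref{core}]
Take a finite covering $X'=T\times Z$ of $X$, with $Z=X_1\times\dots\times X_r$. The image of $\pi_1(X')=\pi_1(T)$ in $\pi_1(B)$ has finite index, since the homotopy fiber has finitely many components. After replacing $T$ by a finite covering, this image is free abelian. Let $B'\to B$ be the corresponding covering and $\pi':X'\to B'$ the lift. Its homotopy fiber $F'$ is, up to homotopy, a connected finite complex. Split $T=T_0\times T_1$ so that $\pi_1(T_0)$ is the kernel of $\pi_1(T)\to\pi_1(B')$.

Pulling back to the universal cover $\ti B$ gives a homotopy fibration $F'\to T_0\times Z\to\ti B$. By the Serre spectral sequence all Betti numbers of $\ti B$ are finite. Since $\ti B$ is a finite dimensional complex, it is rationally finite. The homotopy fiber of $Z\to\ti B$ then has finite Betti numbers too. It is a covering space of $F'$, hence finite dimensional up to homotopy, and so it is rationally finite. Theorem \ref{core} now gives $I$ such that $X_I\to\ti B$ is a rational equivalence, which proves (b). The map in (a) acts on homotopy groups by block triangular matrices, so (a) follows from (b).

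For (c) we use an argument of Blanchard \cite{Bl}, with real coefficients. By (b) we can identify $H^*(B')$ with $S=H^*(T_1\times X_I)$. Then $\pi'^*$ is a ring homomorphism $S\to S\otimes H^*(T_0\times X_J)$ whose component in $S\otimes H^0$ is the identity. Suppose that it has another nonzero component, and let $e>0$ be the least degree of $H^*(T_0\times X_J)$ where this happens. The coefficients with respect to a basis of $H^e$ are derivations $D$ of $S$ of degree $-e$. They vanish on $H^1(T_1)$, because $\pi'$ is trivial on $\pi_1(T_0)$.

Let $\omega$ be a K\"ahler class on $X_I$ and $d=\dim_\C X_I$. We have $D\omega\in H^{\leq1}(T_1)$ and $0=D(\omega^{d+1})=(d+1)\omega^dD\omega$, so $D\omega=0$. If $a\in H^p(X_I)$ is primitive, then $\omega^{d-p+1}Da=0$ and $Da\in H^*(T_1)\otimes H^{<p}(X_I)$, so $Da=0$ by the hard Lefschetz theorem. These classes generate $S$. Hence every $D$ vanishes, which is a contradiction.
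\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} assuming Theorem \ref{core}]
Ghys \cite{Gh} proved that a Riemannian foliation of a closed simply connected manifold can be approximated by generalized Seifert fibrations, that is, by foliations whose leaves are compact with finite holonomy. So suppose that $X$ has such a foliation, of codimension $q$. Its leaf space is a closed oriented $q$-dimensional orbifold. Let $W$ be the manifold of oriented orthonormal frames of this orbifold, and let $E\to X$ be the corresponding principal $SO(q)$-bundle of transverse frames. Then $E\to W$ is an equivariant fiber bundle, whose fiber is the generic leaf. The Borel construction gives a fiber bundle
$$X\simeq E\times_{SO(q)}ESO(q)\to W\times_{SO(q)}ESO(q)$$
with the same fiber. Its base is simply connected and has the rational cohomology of the leaf space. By Theorem \ref{core}, $q=0$ or $q=\dim_\R X$.

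In the second situation, Yamaguchi's fibration theorem \cite{Ya} says that $X$ is a fiber bundle over $B$, contrary to Theorem \ref{main}.
\end{proof}

We now set up the algebra. Until the end of section \ref{sect2} the ground field is $\C$, and ``cdga'' means a nonnegatively graded commutative differential graded algebra. We call a cdga $R$ \emph{simply connected} if $R^0=\C$, $R^1=0$ and each $R^i$ is finite dimensional. We write $\kk=R/R^{>0}$ for the trivial module, and $D^b(R)$ for the derived category of dg modules with finite dimensional total cohomology. Our conventions are $M[j]^i=M^{i+j}$ and $\Ext^j_R(L,M)=\Hom(L,M[j])$. A module is \emph{perfect} if it lies in the thick subcategory generated by $R$.

We use the following standard facts about a simply connected cdga $R$. For semifree resolutions and Sullivan models, see \cite[\S\S 6, 7, 12, 15]{FHT}.
\begin{itemize}
\item[(F1)] Every $M\in D^b(R)$ is a finite iterated extension of shifts of $\kk$. It has a minimal semifree resolution $R\otimes V$, where $V$ is bounded below and finite dimensional in each degree, and $dV\subset R^{>0}\otimes V$. Each $R\otimes V^{\leq j}$ is a perfect submodule. We have $V\cong H(\kk\otimes^L_RM)$ and $\Ext^{-j}_R(M,\kk)=(V^j)^*$, and $M$ is perfect if and only if $\dim V<\infty$.
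\item[(F2)] For $M=\kk$ we have $V^{<0}=0$, $V^0=\C$ and $V^1\cong H^2(R)$. Thus $\Ext^j_R(\kk,\kk)=0$ for $j>0$, and $\Ext^{-1}_R(\kk,\kk)=H^2(R)^*$. A morphism $R\to R'$ induces, by restriction of scalars, a ring homomorphism $\Ext_{R'}(\kk,\kk)\to\Ext_R(\kk,\kk)$. In degree $-1$ it is dual to $H^2(R)\to H^2(R')$.
\item[(F3)] (Eilenberg-Moore) If $R\to R'$ models a map between simply connected rationally finite spaces, with homotopy fiber $F$, then $H(\kk\otimes_R^LR')\cong H^*(F,\C)$. So $F$ is rationally finite if and only if $R'$ is a perfect $R$-module.
\end{itemize}

The next definition is an algebraic version of a connected sum with $S^m\times S^m$.

\begin{defn}
A finite dimensional simply connected cdga $C$ \emph{has a handle} if it is a direct sum of subcomplexes
$$C=\C\oplus\C\eta\oplus\C\eta'\oplus Q\oplus\C\mu,$$
where $\eta,\eta'$ have the same degree $m\geq3$ and $\mu=\eta\eta'\neq0$, and:
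\begin{itemize}
\item[(i)] multiplication followed by the projection to $\C\mu$ is a nondegenerate pairing on $C$;
\item[(ii)] $\eta^2=\eta'^2=0$, $\eta Q=\eta'Q=0$ and $Q\cdot Q\subset Q\oplus\C\mu$;
\item[(iii)] $H^2(Q)\neq0$.
\end{itemize}
\end{defn}

Let $X$ be an irreducible Calabi-Yau manifold and $H=H^*(X,\C)$, with zero differential. If the holonomy is $SU(n)$, put $\widehat H=H$. If it is $Sp(n)$, let $\sigma\in H^{2,0}$ be the class of the symplectic form and put
$$\widehat H=H\otimes\Lambda(s,t),\qquad \deg s=\deg t=1,\quad ds=\sigma,\quad dt=\ov\sigma.$$
In both cases $H^2(\widehat H)=H^2/(H^{2,0}\oplus H^{0,2})\cong H^{1,1}$.

\begin{lemma}\label{handle}
There are quasi-isomorphisms of cdgas $\widehat H\leftarrow \ti C\to C$, where $C$ has a handle.
\end{lemma}
\begin{proof}
For holonomy $SU(n)$, the only nonzero $H^{p,q}$ on the boundary of the Hodge diamond are at its four corners. So we can take $C=\ti C=H$, with $\eta,\eta'$ the classes of the volume form and its conjugate, and $Q=\bigoplus_{0<p,q<n}H^{p,q}$.

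For holonomy $Sp(n)$, give $H^{p,q}$ weight $(p,q)$, and give $s$ and $t$ weights $(2,0)$ and $(0,2)$. The differential of $\widehat H$ preserves weights, and all weights lie in the square $[0,w]^2$, where $w=2n+2$. The weight spaces at the four corners are spanned by the cocycles
$$1,\qquad\eta=s\sigma^n,\qquad\eta'=t\ov\sigma^n,\qquad\mu=\eta\eta',$$
and we set $m=2n+1$. Poincar\'e duality on $X$ shows that multiplication into $\C\mu$ makes the complexes of weights $(p,q)$ and $(w-p,w-q)$ dual to each other.

The sum of the weight spaces with $q=0$ is $\C[\sigma]/(\sigma^{n+1})\otimes\Lambda(s)$, whose cohomology is spanned by $1$ and $\eta$. By symmetry and duality, every weight space on the boundary of the square, other than the corners, is acyclic.

Let $\ti C$ be the sum of $\C$, $\C\eta$, $\C\eta'$ and the weight spaces with $p,q>0$. It is a subalgebra, and its inclusion in $\widehat H$ is a quasi-isomorphism. The weight spaces $(w,q)$ and $(p,w)$ with $0<p,q<w$ are annihilated by $\ti C^{>0}$, since any such product has weight outside the square. They therefore form an acyclic ideal of $\ti C$. Let $C$ be the quotient, and $Q$ the sum of the weight spaces in the open square. Then $C^1=0$, because $s$ and $t$ have been discarded. Properties (i) and (ii) follow from the weights, and $H^2(Q)\cong H^{1,1}\neq0$.
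\end{proof}

\section{Proof of Theorem \ref{core}}\label{sect2}
The algebraic heart of the paper is the following statement.

\begin{theorem}\label{alg}
Let $A$ be a simply connected cdga with finite dimensional cohomology, let $C_1,\dots,C_r$ have handles, and let $A\to C=C_1\otimes\dots\otimes C_r$ be a morphism of cdgas. Assume that $C$ is a perfect $A$-module, and that none of the $r$ quotients $\bigotimes_{j\neq i}C_j$ is. Then $H^2(A)\to H^2(C)$ is surjective.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{core} assuming Theorem \ref{alg}]
Let $F_I$ be the homotopy fiber of $\pi|_{X_I}$. Choose $I$ minimal such that $F_I$ is rationally finite.

Let $A$ be the minimal Sullivan model of $B$ over $\C$. Each $X_i$ is formal \cite{DGMS}, so $\pi|_{X_I}$ is modeled by a morphism $A\to H_I=\bigotimes_{i\in I}H^*(X_i,\C)$ which induces the pullback on cohomology. For $K\subset I$, its composition with the quotient map $H_I\to H_K$ models $\pi|_{X_K}$. By (F3), $H_I$ is perfect over $A$, and $H_K$ is not perfect for $K\subsetneq I$.

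The same is true for the algebras $\widehat H_K=\bigotimes_{i\in K}\widehat H_i$. Indeed, $\widehat H_K$ is obtained from $H_K$ by repeatedly taking the cone of multiplication by a nilpotent cocycle. A vector space with a nilpotent endomorphism is finite dimensional if and only if the kernel and cokernel are. Applying this to $H(\kk\otimes^L_A-)$ at each step, we see that $\widehat H_K$ is perfect exactly when $H_K$ is.

Since $A$ is a Sullivan algebra, $A\to\widehat H_I$ lifts up to homotopy to the tensor product of the algebras $\ti C_i$ of Lemma \ref{handle}. This gives a morphism $A\to\bigotimes_{i\in I}C_i$. Homotopic morphisms define quasi-isomorphic $A$-modules, and all our maps are compatible with the augmentations of the factors. So Theorem \ref{alg} applies. It shows that the pullback followed by the projection to the $(1,1)$ part is a surjection
$$H^2(B,\C)\to H^{1,1}(X_I).$$

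Fix a K\"ahler class $\omega$ on $X_I$. Taking real parts, we find $\beta\in H^2(B,\R)$ whose pullback is $\omega+\theta+\ov\theta$ with $\theta\in H^{2,0}(X_I)$. If $d=\dim_\C X_I$, then
$$\int_{X_I}(\omega+\theta+\ov\theta)^d=\sum_j\frac{d!}{(d-2j)!\,j!\,j!}\int_{X_I}\omega^{d-2j}\,\theta^j\,\ov\theta^j>0,$$
because all terms are nonnegative and the first is positive. Hence $H^{2d}(B,\Q)\neq0$, which is also true when $I$ is empty and $d=0$.

Let $b\geq2d$ and $e\geq 0$ be the top degrees in which $B$ and $F_I$ have nonzero rational cohomology. The term $E_2^{b,e}$ of the Serre spectral sequence survives, so $b+e\leq2d$ and $e=0$. Since $F_I$ is connected, it is rationally acyclic. Thus $X_I\to B$ is an isomorphism on rational homology, and it is a rational equivalence because both spaces are simply connected.
\end{proof}

The proof of Theorem \ref{alg} uses three lemmas, which we prove afterwards.

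\begin{proof}[Proof of Theorem \ref{alg}]
Suppose that a nonzero $a\in H^2(C)^*=\Ext^{-1}_C(\kk,\kk)$ vanishes on the image of $H^2(A)$. After renumbering the factors, we can write $C=C_1\otimes C'$ and
$$a=a_1\otimes1+1\otimes a',\qquad 0\neq a_1\in\Ext^{-1}_{C_1}(\kk,\kk),\quad a'\in\Ext^{-1}_{C'}(\kk,\kk).$$
By Lemma \ref{comm} there is a homogeneous $u\in\Ext_{C_1}(\kk,\kk)$ such that the graded commutator $c=[a_1,u]$ is not nilpotent. Morphisms acting on different tensor factors commute in the graded sense, so
$$c\otimes1=[a,u\otimes1]\quad\text{in }\Ext_C(\kk,\kk).$$
By (F2), $a$ restricts to zero in $\Ext_A(\kk,\kk)$, and therefore so does $c\otimes1$.

For a finite dimensional dg $C'$-module $M$, let $c_M$ be the graded endomorphism $c\otimes\mathrm{id}_M$ of $\kk\otimes M$, regarded in $D^b(A)$. It is natural in $M$, and we have just shown that $c_\kk=0$. Consider an exact sequence $0\to M_1\to M\to M_2\to0$ with $c_{M_1}^i=0$ and $c_{M_2}^j=0$. Then $c_M^j$ factors through a shift of $\kk\otimes M_1$, so $c_M^{i+j}=0$. The module $C'$ has a filtration whose quotients are shifts of $\kk$, obtained by refining the filtration by degree. Hence $c_{C'}^l=0$ for $l=\dim C'$.

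Let $\mathcal S$ be the singularity category of $A$, that is, the Verdier quotient of $D^b(A)$ by the perfect modules. The $A$-module $C$ is perfect, and by property (i) it is isomorphic to a shift of its linear dual. So by Lemma \ref{finite} the morphism spaces of $\mathcal S$ are finite dimensional. Consider the exact functor
$$\Phi:D^b(C_1)\to\mathcal S,\qquad \Phi(L)=L\otimes C'.$$
It sends $C_1$ to zero, and it sends the nonzero morphism $c^l$ to zero. Lemma \ref{faithful} then gives $\Phi(\kk)=0$. This says that $C'$ is perfect over $A$, contrary to the assumption.
\end{proof}

\begin{lemma}\label{comm}
If $C$ has a handle, there is $u\in\Ext_C^{1-m}(\kk,\kk)$ such that $[a,u]$ is not nilpotent for any nonzero $a\in\Ext_C^{-1}(\kk,\kk)$.
\end{lemma}
\begin{proof}
Let $u$ be the class of the extension
$$0\to\C\eta\to C/(\C\eta'\oplus Q\oplus\C\mu)\to\kk\to0.$$
Given $a\neq0$, choose a cocycle $x_0\in C^2=Q^2$ with $a(x_0)=1$. Let $R=\C[x,y]/(xy,y^2)$, with $\deg x=2$, $\deg y=m$ and zero differential. By (ii) there is a morphism $R\to C$ sending $x$ to $x_0$ and $y$ to $\eta$.

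As an associative algebra, $R$ is defined by the quadratic monomial relations $xy=yx=y^2=0$. It is therefore Koszul, and its Ext algebra is the quadratic dual \cite{Pr}:
$$\Ext_R(\kk,\kk)=\C\langle\alpha,\gamma\rangle/(\alpha^2),$$
where $\alpha,\gamma$ are dual to $x,y$. Up to sign, $a$ and $u$ restrict to $\alpha$ and $\gamma$. The words not containing $\alpha\alpha$ form a basis of this algebra, and the word $(\alpha\gamma)^l$ occurs in $[\alpha,\gamma]^l$ with coefficient $1$. So $[a,u]^l\neq0$ for all $l$.
\end{proof}

The first step of the next proof is the argument that the Gorenstein property descends to the base of a fibration, cf.\ \cite{FHT2}.

\begin{lemma}\label{finite}
Let $A$ be a simply connected cdga with finite dimensional cohomology. Assume that some nonzero perfect module $G$ is isomorphic to a shift of $G^*$. Then the morphism spaces of the singularity category $\mathcal S$ of $A$ are finite dimensional.
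\end{lemma}
\begin{proof}
By adjunction $\RHom_A(\kk,G^*)=(\kk\otimes_A^LG)^*$, so $\RHom_A(\kk,G)$ has finite dimensional cohomology. Since $G$ is perfect,
$$\RHom_A(\kk,G)\cong\RHom_A(\kk,A)\otimes^L_AG.$$
We can compute $\RHom_A(\kk,A)$ using a relative Sullivan algebra $A\to\ov A$ with $\ov A\simeq\C$. The result is a module over $\ov A$, and hence is quasi-isomorphic to a direct sum of shifts of $\kk$. As $\kk\otimes^L_AG\neq0$, this sum is finite. By (F1), the total space $\Ext_A(L,A)$ is then finite dimensional for every $L\in D^b(A)$.

Now let $L,M\in D^b(A)$, let $A\otimes V$ be the minimal resolution of $M$, and put $M_j=(A\otimes V)/(A\otimes V^{\leq j})$. The map $M\to M_j$ is invertible in $\mathcal S$. A morphism $L\to M$ in $\mathcal S$ is a fraction $L\to M'\leftarrow M$, where $M'$ is the cone of a map $P\to M$ with $P$ perfect. Perfect modules are compact, so this map factors through some $A\otimes V^{\leq j}$, and then $M\to M_j$ factors through $M'$. Thus every element of $\Hom_{\mathcal S}(L,M)$ comes from $\Hom(L,M_j)$ for all large $j$.

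The kernel of $M_j\to M_{j+1}$ is a finite sum of copies of $A[-j-1]$. By the first paragraph $\Hom(L,A[-j])=0$ for large $j$, so $\Hom(L,M_j)\to\Hom(L,M_{j+1})$ is eventually surjective. Hence $\Hom_{\mathcal S}(L,M)$ is a quotient of a single $\Hom(L,M_j)$, which is finite dimensional by (F1).
\end{proof}

\begin{lemma}\label{faithful}
Let $C$ have a handle, let $\mathcal S$ be a $\C$-linear triangulated category with finite dimensional morphism spaces, and let $\Phi:D^b(C)\to\mathcal S$ be an exact functor with $\Phi(C)=0$. If $\Phi(c)=0$ for some nonzero homogeneous $c\in\Ext_C(\kk,\kk)$, then $\Phi(\kk)=0$.
\end{lemma}
\begin{proof}
Put $N=2m$ and $\mm=C^{>0}$, and let $\iota:\kk[-N]=\C\mu\to\mm$ be the inclusion. We first show that
\begin{equation}\label{iota}
\Phi(\iota)=0.
\end{equation}
By (i) we have $C[N]\cong C^*$. For every perfect $P$ and every $M\in D^b(C)$, this gives an isomorphism
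\begin{equation}\label{dual}
\Hom(M,P[N])\cong\Hom(P,M)^*,
\end{equation}
natural in $M$ and $P$.

Write $c:\kk\to\kk[-j]$, with $j\geq0$. Let $C\otimes V$ be the minimal resolution of $\kk$, let $P=C\otimes V^{\leq j}$, and let $\ve:P\to\kk$ be the augmentation, with kernel $P^+$. By minimality, $\Hom(P,\kk)=\C\ve$, and $c\circ\ve$ is a nonzero element of $\Hom(P,\kk[-j])=(V^j)^*$. By \eqref{dual} there is $g:\kk[-j]\to P[N]$ which pairs nontrivially with $c\circ\ve$. By naturality $g\circ c$ pairs nontrivially with $\ve$, so it spans the one dimensional space $\Hom(\kk,P[N])$.

This space is also spanned by the composition
\begin{equation}\label{comp}
\kk\xrightarrow{\ \iota[N]\ }\mm[N]\to C[N]\to P[N].
\end{equation}
Indeed, $\kk\to C[N]$ is nonzero on cohomology, and $\Hom(\kk,C[N])\to\Hom(\kk,P[N])$ is dual to the isomorphism $\Hom(P,\kk)\to\Hom(C,\kk)$. After rescaling $g$, we may assume that $g\circ c$ equals \eqref{comp}.

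By (F2) we have $\Hom(\kk[-j],\kk[N])=0$, so $g$ lifts to $\ti g:\kk[-j]\to P^+[N]$. Also $\Hom(\kk,\kk[N-1])=0$, so the map $\Hom(\kk,P^+[N])\to\Hom(\kk,P[N])$ is injective. It follows that $\ti g\circ c$ is the composition of $\iota[N]$ with the inclusion $\mm[N]\to P^+[N]$. The quotient $P^+/\mm=P/C$ is perfect, so $\Phi$ turns this inclusion into an isomorphism. Since $\Phi(c)=0$, we obtain \eqref{iota}.

Now we use the handle. Regard $Q$ as the $C$-module $(Q\oplus\C\mu)/\C\mu$. By (ii) there is an isomorphism of dg modules
$$\mm/\C\mu\cong\kk[-m]\oplus\kk[-m]\oplus Q.$$
Put $K=\Phi(\kk)$. The triangle $\mm\to C\to\kk$ gives $\Phi(\mm)\cong K[-1]$. By \eqref{iota}, the image of the triangle $\C\mu\to\mm\to\mm/\C\mu$ splits, and so
\begin{equation}\label{count}
K[-m]\oplus K[-m]\oplus\Phi(Q)\cong K[-1]\oplus K[1-N].
\end{equation}
Since morphism spaces are finite dimensional, the Krull-Schmidt theorem holds in the idempotent completion of $\mathcal S$ (see \cite{Kr}). There the number of indecomposable summands of an object is finite, additive, and invariant under shifts. Counting summands in \eqref{count} gives $\Phi(Q)=0$.

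Finally let $\ov C=C/(\C\eta\oplus\C\eta'\oplus\C\mu)=\C\oplus Q$. The augmentation $\ov C\to\kk$ has kernel $Q$, so $\Phi$ sends it to an isomorphism. By (iii) we can choose a nonzero cocycle $x\in Q^2$, and a linear form $\lambda$ on $Q^2$ with $\lambda(x)=1$. As $Q$ vanishes below degree $2$, $\lambda$ extends by zero to a morphism of dg modules $Q[2]\to\kk$. The augmentation is the composition
$$\ov C\xrightarrow{\ \cdot x\ }Q[2]\xrightarrow{\ \lambda\ }\kk,$$
so $\Phi$ also sends it to zero. Therefore $K=0$.
\end{proof}

\begin{rk}
Theorem \ref{core} also holds if some factors are arbitrary simply connected compact K\"ahler manifolds of dimension $n\geq3$ with $h^{n,0}>0$ and $h^{p,0}=0$ for $0<p<n$. In Lemma \ref{handle} one takes for $\eta$ any nonzero class in $H^{n,0}$, for $\eta'$ its conjugate, and for $Q$ the orthogonal complement of $1,\eta,\eta',\eta\eta'$. This covers complete intersections of dimension at least three with positive geometric genus. Some hypothesis on holomorphic forms is needed, as the twistor fibration $\mathbb{CP}^3\to S^4$ shows.
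\end{rk}

\section{The holomorphic case}\label{sect3}
We now combine Theorem \ref{main1} with the positivity of K\"ahler classes.

\begin{proof}[Proof of Theorem \ref{main2}]
We first check that $f$ is a quasifibration, meaning that each fiber is weakly equivalent to the homotopy fiber under the natural inclusion. Let $U$ be one of the open sets in the definition of a homotopy fiber bundle. Every $y\in U$ has arbitrarily small contractible open neighborhoods $V\subset U$ such that $f^{-1}(y)\hookrightarrow f^{-1}(V)$ is a homotopy equivalence. For these $V$, the map
$$f^{-1}(V)\to V\times f^{-1}(U),\qquad x\mapsto(f(x),x),$$
is a homotopy equivalence. Weak equivalences can be detected over a basis-like open cover \cite[Theorem 6]{Mc}, so this map is a weak equivalence for every open $V\subset U$. It is also an equivalence on each fiber. So $f$ is a quasifibration over every open subset of $U$, and hence over $Y$ by the criterion of Dold and Thom \cite{DT}.

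Since $Y$ and the fibers of $f$ are finite polyhedra, Theorem \ref{main1} applies. It gives a holomorphic map
$$f':X'=T\times X_I\times X_J\to Y'$$
of finite unramified coverings, and a splitting $T=T_0\times T_1$. The map $f'$ is again a quasifibration, and it is surjective on $\pi_1$. So its fibers are connected, and the fundamental group of each fiber has image $\pi_1(T_0)$ in $\pi_1(T)$. If $G$ is a smooth fiber, it follows that $T_0$ is the image of the induced homomorphism $\mathrm{Alb}(G)\to T$. Hence $T_0$ is a complex subtorus, and the projection
$$p:X'\to T/T_0\times X_I$$
is a holomorphic fiber bundle.

We claim that $f'$ and $p$ have the same fibers. The map from a fiber of $f'$ to $T/T_0$ is trivial on $\pi_1$. It therefore lifts to a vector space, and is constant. Let $\omega$ and $\omega'$ be K\"ahler forms on $X_I$ and $X'$. By part (c) of Theorem \ref{main1}, the class of $\omega$ on $X'$ is pulled back from $Y'$. So
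$$\int_Z\omega\wedge\omega'^{\,\dim Z-1}=0$$
for every positive dimensional irreducible component $Z$ of a fiber, and $Z$ projects to a point of $X_I$. Thus each fiber of $f'$ is contained in a fiber of $p$.

By part (b), $Y'$ has the rational cohomology of $T_1\times X_I$, so it has the same dimension. Every fiber of $f'$ therefore has dimension at least that of the fibers of $p$. The latter are irreducible, and the claim follows.

Since $Y'$ is normal, $f'_*\mathcal O_{X'}=\mathcal O_{Y'}$, and the claim identifies $Y'$ with $T/T_0\times X_I$ and $f'$ with $p$. Hence $Y$ is smooth, and it is Calabi-Yau because its finite unramified covering $Y'$ is. Over a small coordinate ball in $Y$, the coordinate vector fields lift to holomorphic vector fields on $X'$, since $p$ is a bundle. Averaging over the sheets of $X'\to X$ gives holomorphic lifts on $X$, and their flows trivialize $f$ locally.
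\end{proof}

\begin{thebibliography}{99}
\bibitem{AAM} H. Ananthnarayan, L.L. Avramov, W.F. Moore, {\em Connected sums of Gorenstein local rings}, J. Reine Angew. Math. {\bf 667} (2012), 149--176.
\bibitem{ARS} M. Auslander, I. Reiten, S.O. Smal\o, {\em Representation theory of Artin algebras}, Cambridge University Press, 1995.
\bibitem{Ba} D. Baraglia, {\em Moduli of coassociative submanifolds and semi-flat $G_2$-manifolds}, J. Geom. Phys. {\bf 60} (2010), 1903--1918; arXiv:0902.2135.
\bibitem{Be} A. Beauville, {\em Vari\'et\'es K\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. {\bf 18} (1983), 755--782.
\bibitem{Bl} A. Blanchard, {\em Sur les vari\'et\'es analytiques complexes}, Ann. Sci. \'Ecole Norm. Sup. (3) {\bf 73} (1956), 157--202.
\bibitem{Bo} F.A. Bogomolov, {\em K\"ahler manifolds with trivial canonical class}, Math. USSR Izv. {\bf 8} (1974), 9--20.
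\bibitem{Bu} R.-O. Buchweitz, {\em Maximal Cohen-Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.
\bibitem{CG} A. Casson, D.H. Gottlieb, {\em Fibrations with compact fibres}, Amer. J. Math. {\bf 99} (1977), 159--189.
\bibitem{CKSW} M. Corr\^ea, J. Koll\'ar, S. Schreieder, B. Wang, {\em Invisible singularities in complex algebraic geometry}, arXiv:2608.10973.
\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, {\em Real homotopy theory of K\"ahler manifolds}, Invent. Math. {\bf 29} (1975), 245--274.
\bibitem{DT} A. Dold, R. Thom, {\em Quasifaserungen und unendliche symmetrische Produkte}, Ann. of Math. (2) {\bf 67} (1958), 239--281.
\bibitem{FL} H. Fang, Z. Lu, {\em Generalized Hodge metrics and BCOV torsion on Calabi-Yau moduli}, J. Reine Angew. Math. {\bf 588} (2005), 49--69.
\bibitem{FHT2} Y. F\'elix, S. Halperin, J.-C. Thomas, {\em Gorenstein spaces}, Adv. Math. {\bf 71} (1988), 92--112.
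\bibitem{FHT} Y. F\'elix, S. Halperin, J.-C. Thomas, {\em Rational homotopy theory}, Grad. Texts in Math. 205, Springer, 2001.
\bibitem{FK} J. Fern\'andez de Bobadilla, J. Koll\'ar, {\em Homotopically trivial deformations}, J. Singul. {\bf 5} (2012), 85--93.
\bibitem{Gh} \'E. Ghys, {\em Feuilletages riemanniens sur les vari\'et\'es simplement connexes}, Ann. Inst. Fourier (Grenoble) {\bf 34} (1984), no. 4, 203--223.
\bibitem{Kr} H. Krause, {\em Krull-Schmidt categories and projective covers}, Expo. Math. {\bf 33} (2015), 535--549.
\bibitem{LMR} J. Lin, V.F. Majewski, J. Rzemieniecki, {\em Non-existence of smooth full-holonomy Cayley fibrations}, arXiv:2603.26920.
\bibitem{Mc} M.C. McCord, {\em Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. {\bf 33} (1966), 465--474.
\bibitem{Or} D. Orlov, {\em Triangulated categories of singularities and D-branes in Landau-Ginzburg models}, Proc. Steklov Inst. Math. {\bf 246} (2004), 227--248.
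\bibitem{Pr} S.B. Priddy, {\em Koszul resolutions}, Trans. Amer. Math. Soc. {\bf 152} (1970), 39--60.
\bibitem{SYZ} A. Strominger, S.-T. Yau, E. Zaslow, {\em Mirror symmetry is $T$-duality}, Nuclear Phys. B {\bf 479} (1996), 243--259.
\bibitem{TZ} V. Tosatti, Y. Zhang, {\em Triviality of fibered Calabi-Yau manifolds without singular fibers}, Math. Res. Lett. {\bf 21} (2014), 905--918; arXiv:1309.3773.
\bibitem{Ya} T. Yamaguchi, {\em Collapsing and pinching under a lower curvature bound}, Ann. of Math. (2) {\bf 133} (1991), 317--357.
\bibitem{Y} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.
\bibitem{ZZ} Y. Zhang, K. Zuo, {\em Calabi-Yau varieties with semi-stable fibre structures}, Manuscripta Math. {\bf 126} (2008), 273--291.
\end{thebibliography}
\end{document}
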